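\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{intro}{Theorem}[section]
\newtheorem{lintro}[intro]{Lemma}
\newtheorem{cintro}[intro]{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\jj}{\mathfrak{j}}
\newcommand{\FV}{\mathrm{FV}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\pf}{\noindent{\bf Proof.}\quad}
\newcommand{\fin}{\hspace*{\fill}$\diamondsuit$\medskip}
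\begin{document}
\title{Filling with finite coefficients in Lie groups and in polycyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent For every connected Lie group and every polycyclic group we determine all the dimensions in which cycles modulo $m$ have polynomial filling. The $k$-cycles fail to have it exactly when some principal weights positively span a subspace of dimension $k$. For diagonal groups we find the exact order in these dimensions and Euclidean bounds below the first of them. As a byproduct we obtain a polycyclic group whose filling area is exponential over $\Z$ and quadratic modulo every integer $m\geq 2$.
\end{abstract}

\section{Introduction}

This paper is about the filling of cycles of arbitrary dimension in connected Lie groups and in polycyclic groups. For a ring of coefficients $\Lambda$, the filling function $\FV^{k+1}_\Lambda(V)$ is the volume needed to fill every $k$-cycle of volume at most $V$ by a $(k+1)$-chain (see Section \ref{fil}). Its order is a quasi-isometry invariant. For $k=1$ and $\Lambda=\Z/2\Z$ it measures the filling of loops by surfaces which need not be orientable.

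Each of the groups above is quasi-isometric to a {\it triangulable} group, that is, to a closed connected group of real triangular matrices \cite[\S\S 1.1, 1.3]{CT}. Let $\mathfrak g$ be the Lie algebra of a triangulable group and let $\uu$ be the intersection of its lower central series. The weights of $\mathfrak g$ on $\uu/[\uu,\uu]$ are called {\it principal weights}. They are finitely many nonzero linear forms on $\mathfrak g/\uu$. A set of linear forms {\it positively spans} a linear subspace $E$ if its nonnegative linear combinations are exactly the elements of $E$. We call an integer $k\geq 1$ {\it critical} if some set of principal weights positively spans a subspace of dimension $k$. For instance, $1$ is critical in the group $Sol$, which has two opposite weights.

The filling of loops by disks has a long history. It is exponential in $Sol$ \cite{ECH}. C. Dru\c{t}u proved that it is quadratic in a large class of solvable groups acting on horospheres in rank at least $3$ \cite{Dr}; see also \cite{LP}. M. Gromov had suggested that $Sol$ accounts for every failure of polynomial filling \cite[5.A$_9$]{Gr}. Y. Cornulier and R. Tessera, extending work of H. Abels \cite{Ab}, showed that this is not so: the filling is exponential if $1$ is critical or if $H_2(\uu)$ has the weight zero, and it is polynomially bounded otherwise \cite{CT}.

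In higher dimensions the results concern particular families. Nilpotent groups have polynomial filling in every dimension \cite{Pa}. Euclidean bounds in an initial range of dimensions are due to R. Young for the groups $Sol_{2n-1}$ \cite{Y2}, and to E. Leuzinger and R. Young for horospheres \cite{LY1} and for lattices in semisimple groups \cite{LY2}. Filling with other coefficients than $\Z$ was proposed in \cite{Gr}, and X. Li and F. Manin constructed subgroups of CAT(0) groups in which the coefficients matter \cite{LM}.

We prove that with finite coefficients Gromov's picture is the right one, for all Lie groups and in all dimensions.

\begin{intro}\label{T1}
Let $G$ be a connected Lie group or a virtually polycyclic group, the critical integers being those of any triangulable group quasi-isometric to $G$. Let $k\geq 1$, $m\geq 2$ and $\Lambda=\Z/m\Z$.
\begin{itemize}
\item[(1)] If $k$ is not critical then $\FV^{k+1}_\Lambda$ is polynomially bounded.
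\item[(2)] If $k$ is critical then both $\FV^{k+1}_\Lambda$ and $\FV^{k+1}_\Z$ have order at least $\exp(V^c)$ for some $c>0$.
\end{itemize}
In particular the set of critical integers is a quasi-isometry invariant.
\end{intro}

In (1) nothing is assumed about the dimensions smaller than $k$, in which the filling may be exponential.

The estimates can be made sharp in the following class. A {\it diagonal group} is a semidirect product $U\rtimes A$, where $U$ is a simply connected nilpotent Lie group, $A\simeq\R^d$ acts diagonalizably on its Lie algebra $\uu$, and zero is not a weight of $\uu/[\uu,\uu]$.

\begin{intro}\label{T2}
Let $G=U\rtimes A$ be a diagonal group and let $\Lambda=\Z/m\Z$.
\begin{itemize}
\item[(1)] If $k$ is critical then $\FV^{k+1}_\Lambda$ and $\FV^{k+1}_\Z$ have the order of $\exp(V^{1/k})$.
\item[(2)] If none of $1,\dots,k$ is critical then the order of $\FV^{k+1}_\Lambda$ is at most that of $V^{(k+1)/k}$, with equality if $k<\dim A$.
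\end{itemize}
\end{intro}

The hypothesis in (2) is the tameness condition of R. Bieri and J. Groves \cite{BG}, imposed on the abelianization of $U$ only. Neither of the two polynomial estimates is true over $\Z$.

\begin{cintro}\label{C3}
There is a polycyclic group of Hirsch length $8$ in which $\FV^2_\Z$ is exponential, while $\FV^2_{\Z/m\Z}$ is quadratic for every $m\geq2$.
\end{cintro}

We do not determine the integral filling functions in the noncritical dimensions. What Theorem \ref{T1} says about them is that the remaining obstructions are divisible: at polynomial cost, every integral cycle is homologous to $m$ times another one.

\medskip

{\it Examples}:

\smallskip

(1) Consider a symmetric space of noncompact type and of rank $r\geq2$, and a ray in it which is not contained in a proper factor. Its horospheres are diagonal groups. The principal weights are the restrictions of the simple roots to a hyperplane. They satisfy one linear relation, with all coefficients positive, so $r-1$ is the only critical integer.

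\smallskip

(2) In the product of two such horospheres, both taken in rank $3$, the critical integers are $2$ and $4$. Modulo $m$ the filling of $k$-cycles is polynomial for $k=1$, $k=3$ and $k\geq5$. It has the orders $\exp(V^{1/2})$ and $\exp(V^{1/4})$ for $k=2$ and $k=4$.

\medskip

We now describe the plan of the proof. In Section \ref{prel} we compare a triangulable group with a diagonal group, up to polynomial distortion.

The reason why finite coefficients help can be seen on loops. If $H_2(\uu)$ has the weight zero then there are short loops $\gamma_t$ whose lifts to a central extension by $\R$ have a very large holonomy $t$. But $\gamma_t$ has the same holonomy as $m\gamma_{t/m}$, which is zero modulo $m$. A related phenomenon is known for the finiteness properties of quotients of Abels' group \cite[Remarks A5.11]{St}. We use it in the following form: over $\Z/m\Z$, the augmentation ideals of divisible normal subgroups of $U$ are commuting idempotents.

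In Section \ref{cos} we pass to an ultralimit. The idea of filling first in a limit space made of flats is the one of \cite{Dr}. Instead of an asymptotic cone we use a nerve of cosets, in the sense of \cite{AH}, over an ultrapower of $\R$. For a subspace $E$, let $J_E$ be the normal subgroup generated by the weight spaces with weights outside $E$. The main step, Theorem \ref{van}, says that the homology in degree $k$ is annihilated by the product of the augmentation ideals of the $J_E$ with $\dim E\leq k$.

In Section \ref{main} the complex of chains of $G$ is cut into pieces, one for each $E$. The piece of $E$ has polynomial filling below $\dim E$ by Theorem \ref{van}, and above $\dim E$ by a covering argument. Only the degree $\dim E$ is left, and only if principal weights positively span $E$. In that case we construct cycles which are hard to fill. Three auxiliary lemmata are proved in the Appendix.

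\smallskip

{\it Notations}: Unless otherwise stated, chains have coefficients in $\Lambda=\Z/m\Z$. The letters $C$ and $c$ denote positive constants depending on $G$, $m$ and the degrees considered; they may change from line to line.

\section{Preliminaries}\label{prel}

\subsection{Filling volume, filling order}\label{fil}

Let $G$ be a triangulable group with a left invariant Riemannian metric. We fix a triangulation of bounded geometry, bilipschitz equivalent to $G$ \cite{At}. The {\it volume} of a simplicial chain is the number of simplices with nonzero coefficient; over $\Z$ they are counted with the absolute values of their coefficients. Then $\FV^{k+1}_\Lambda(V)$ is the least number $M$ such that every $k$-cycle of volume at most $V$ bounds a chain of volume at most $M$. The order of $f$ is at most that of $g$ if $f(x)\leq Cg(Cx+C)+Cx+C$. The order of a filling function is a quasi-isometry invariant (see \cite{LM}), so we only consider triangulable groups.

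We denote by $\LL(G)$ the complex of Lipschitz singular chains. The {\it mass} of such a chain is the sum of the volumes of its simplices, counted as above. We use the deformation theorem (\cite[\S 10.3]{ECH}, \cite{Fl}) in the following form. A Lipschitz cycle of mass $V$ is homologous to a simplicial cycle of volume at most $CV$, through a chain of mass at most $CV$ lying in a bounded neighborhood of it. If a simplicial cycle bounds a Lipschitz chain of mass $M$ then it bounds a simplicial chain of volume at most $CM$.

\subsection{Triangulable groups and diagonal groups}

Let $G=U\rtimes A$ be a diagonal group, $\uu=\bigoplus_\lambda\uu_\lambda$, where $a\in A$ acts on $\uu_\lambda$ by $e^{\lambda(a)}$. We fix Euclidean norms on $A$ and on the $\uu_\lambda$, and we put
$$
\Big|\sum x_\lambda\Big|_a^2=\sum e^{-2\lambda(a)}|x_\lambda|^2,\qquad |u|_a=|\log u|_a\quad(u\in U).
$$
The first expression is convex in $a$. In the coordinates $(u,a)\mapsto ua$, the metric $|u^{-1}du|_a^2+|da|^2$ is left invariant. We call $a$ the {\it height} of the point $(u,a)$, and $|a|+\log(1+|u|_0)$ its {\it size}. A point at distance $r\geq 1$ from the identity has size at most $Cr$. A product of two points of size at most $r$, $r\geq1$, has size at most $Cr$.

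If $\jj$ is a graded ideal of $\uu$ and $J=\exp\jj$, then $G/J$ is diagonal. We give it the quotient norms, so that the projection increases neither distances nor sizes.

\begin{lemma}\label{model}
For every triangulable group $G$ there are a diagonal group $G_0=U\rtimes A$ with the same critical integers and a diffeomorphism $G_0\to G$ whose differential at $(u,a)$, as well as its inverse, has norm at most $C(1+|a|)^C$. A point at distance $r\geq2$ from the identity in $G$ has size at most $r^C$ in $G_0$.
\end{lemma}

\pf Let $\mathfrak c$ be a Cartan subalgebra of $\mathfrak g$. Its generalized weight spaces grade $\mathfrak g$ and $\uu$, and $\mathfrak g=\uu+\mathfrak c$. Let $A$ be a linear complement of $\uu\cap\mathfrak c$ in $\mathfrak c$. The weights extend to characters of $\mathfrak g$, so they are forms on $\mathfrak g/\uu\simeq A$. We let the vector group $A$ act on $\uu_\lambda$ by $e^\lambda$. Since $[\mathfrak g,\uu]=\uu$, this defines a diagonal group $G_0$, with the same principal weights as $G$.

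The map $(u,a)\mapsto u\exp a$ is a diffeomorphism onto $G$, because $G/U$ is nilpotent and simply connected. It pulls the Maurer--Cartan form of $G$ back to
$$
e^{-\ad a}(u^{-1}du)+\frac{1-e^{-\ad a}}{\ad a}(da).
$$
On $\uu_\lambda$ the operator $e^{-\ad a}$ is $e^{-\lambda(a)}$ times a unipotent operator which is polynomial in $a$. The second term is polynomial in $a$, as $\mathfrak c$ is nilpotent. So this form is obtained from the Maurer--Cartan form of $G_0$ by applying a polynomial matrix, which preserves $\uu$ and is unipotent on $\uu$ and on $\mathfrak g/\uu$. Its inverse is polynomial too.

Finally $a$ is the exponential coordinate of $G/U$. Hence $|a|\leq r^C$ along a path of length $r$ starting at the identity of $G$, and this path has length at most $r^C$ in $G_0$.\fin

\subsection{Straight simplices, polynomial exactness}\label{straight}

Let $G$ be diagonal. Given $u_0,\dots,u_j\in U$ and a point $t$ of the standard simplex $\Delta^j$, there is a unique $u=\mathrm{bar}(t;u_0,\dots,u_j)$ such that $\sum t_i\log(u^{-1}u_i)=0$, and it is polynomial in $t$ and in the $u_i$ (compare \cite{BK}). This follows by induction on the nilpotency class: a solution modulo the center is corrected in a unique way by a central element. By uniqueness, barycenters commute with left translations and with homomorphisms.

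Let $\TT(G)$ be the complex whose basis in degree $j$ consists of all the tuples $s=(g_0,\dots,g_j)$ of points $g_i=(u_i,a_i)$, with the usual boundary. The {\it straight simplex} and the {\it width} of $s$ are
$$
\st(s)(t)=\Big(\mathrm{bar}(t;u_0,\dots,u_j),\ \sum t_ia_i\Big),\qquad
w(s)=\max_{i,l,p}|u_i^{-1}u_l|_{a_p}.
$$
The chain map $\st:\TT(G)\to\LL(G)$ commutes with left translations and with the projections $G\to G/J$. By convexity, $|u_0^{-1}u_i|_a\leq w(s)$ at every height $a$ of $\st(s)$. After a translation by $(u_0,a)^{-1}$ we deduce that
\begin{equation}\label{lip}
\mathrm{Lip}(\st(s))\leq C\big(\mathrm{diam}\{a_0,\dots,a_j\}+(1+w(s))^C\big).
\end{equation}
If the vertices have size at most $r$, $r\geq 1$, then all the points of $\st(s)$ have size at most $Cr$.

The {\it complexity} of a Lipschitz chain is the least integer $n\geq2$ which bounds the number of its simplices, their Lipschitz constants and the sizes of their points. We say that a complex made of Lipschitz chains is {\it polynomially exact in degree $j$} if every $j$-cycle of complexity $n$ bounds a chain of complexity at most $n^C$.

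The {\it fiber} of a chain map $\varphi:B\to D$ is the complex $F_j=B_j\oplus D_{j+1}$ with boundary $\partial(x,y)=(\partial x,\varphi x-\partial y)$.

\begin{remark}\label{fib}
(a) If $B$ is exact in degree $j$ and $D$ is exact in degree $j+1$ then $F$ is exact in degree $j$.

(b) If $F$ and $D$ are exact in degree $j$ then so is $B$.

Each of the two diagram chases uses two fillings. Therefore both statements also hold for polynomial exactness, when $\varphi$ is induced by projections.
\end{remark}

Let $B$ be a complex for which complexes $B/J$ and compatible projections are defined, for instance $B=\LL(G)$ and $B/J=\LL(G/J)$. We define the {\it cube} $Q(J_1,\dots,J_i;B)$ as $B$ if $i=0$, and otherwise as the fiber of
$$
Q(J_1,\dots,J_{i-1};B)\longrightarrow Q(J_1,\dots,J_{i-1};B/J_i).
$$
Its term of degree $j$ is the sum of the $(B/\prod_{l\in L}J_l)_{j+|L|}$ over $L\subset\{1,\dots,i\}$. It is bounded below, and up to isomorphism it does not depend on the order of the $J_l$.

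\begin{lemma}\label{small}
In a cube of $\LL(G)$, every $j$-cycle of complexity $n$ is homologous, through a chain of complexity at most $n^C$, to a cycle $\st(z)$. Here $z$ is a cycle in the corresponding cube of $\TT(G)$, made of at most $n^C$ tuples of diameter at most $1$, with vertices of size at most $n$.
\end{lemma}

\pf We apply the barycentric subdivision $C\log n$ times to all the components, so that all simplices get diameter at most $1$. The new cycle and the standard chain homotopy have complexity at most $n^C$. We then replace each simplex $\sigma$ by the tuple $s$ of its vertices. A homotopy from $\sigma$ to $\st(s)$ is obtained by joining $\sigma(t)$ to $\st(s)(t)$ with a straight segment. By homogeneity its Lipschitz constant is at most $C(1+\mathrm{Lip}\,\sigma)$. These operations are compatible with faces and with projections, so they act on cubes.\fin

\section{Coset complexes over an ultrapower}\label{cos}

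\subsection{Augmentation ideals of divisible groups}

By a {\it rational group} we mean the exponential $\Gamma$ of a nilpotent Lie algebra over $\Q$, of any dimension, regarded as a discrete group. Its {\it rational subgroups} are the exponentials of the $\Q$-subalgebras. Intersections of rational subgroups are rational, and so are products if one factor is normal.

The integral homology of a $\Q$-vector space in positive degree is an exterior power of it, so it is uniquely divisible. Using a central series we get
\begin{equation}\label{acyc}
H_q(\Gamma;N)=0\quad\mbox{for all }q>0\mbox{ and all $\Lambda$-modules $N$ with trivial action.}
\end{equation}

For a normal rational subgroup $J$, let $I(J)$ be the kernel of $\Lambda[\Gamma]\to\Lambda[\Gamma/J]$. We call a complex $B$ of $\Lambda[\Gamma]$-modules {\it admissible} if it is bounded below and its terms are direct sums of modules $\Lambda[\Gamma/L]$ with $L$ rational. For such a complex $B/J$ denotes the complex of $J$-coinvariants, which is again admissible.

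\begin{lemma}\label{ideals}
Let $J_1,\dots,J_r$ be normal rational subgroups of $\Gamma$ and let $I=I(J_1)\cdots I(J_r)$.
\begin{itemize}
\item[(a)] We have $I=\bigcap_i I(J_i)$. In particular the ideals $I(J)$ commute and are idempotent. Also $I(J_1J_2)=I(J_1)+I(J_2)$.
\item[(b)] The functor $Q(J_1,\dots,J_r;\,\cdot\,)$ preserves quasi-isomorphisms of admissible complexes.
\item[(c)] For $B$ admissible, $Q(J_1,\dots,J_r;B)$ is exact in all degrees $j\leq k$ if and only if $I$ annihilates $H_j(B)$ for all $j\leq k$.
\end{itemize}
\end{lemma}

\pf Tensor products are taken over $R=\Lambda[\Gamma]$. By Shapiro's lemma $\mathrm{Tor}_q(\Lambda[\Gamma/J],\Lambda[\Gamma/L])$ is a direct sum of copies of $H_q(J\cap L;\Lambda)$, so it vanishes for $q>0$ by (\ref{acyc}). Thus $B/J$ represents the derived tensor product $\Lambda[\Gamma/J]\otimes^{\mathbf L}B$, and $Q(J;B)$ represents $I(J)\otimes^{\mathbf L}B$. By iteration,
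$$
Q(J_1,\dots,J_r;B)\simeq I(J_1)\otimes^{\mathbf L}\cdots\otimes^{\mathbf L}I(J_r)\otimes^{\mathbf L}B ,
$$
compatibly with the maps to $B$. This proves (b).

Take $B=R$. The left side has no terms in positive degree and the right side has no homology in negative degree. So the homology is concentrated in degree $0$. There it is $\bigcap I(J_i)$ on the left, while on the right it is the ordinary tensor product, whose image in $R$ is $I$. This proves the first statement in (a); the last one follows from $xy-1=x(y-1)+(x-1)$. We also obtain that the derived product of the $I(J_i)$, in any order, is the bimodule $I$. Hence the cube of $B$ represents $I\otimes^{\mathbf L}B$.

If $I(J_i)N=0$ then $I(J_i)\otimes^{\mathbf L}N=0$ by (\ref{acyc}), and so $I\otimes^{\mathbf L}N=0$. A module annihilated by $I$ has a finite filtration with quotients of this type. Thus, if $I$ annihilates $H_j(B)$ for $j\leq k$, all the groups $\mathrm{Tor}_q(I,H_j(B))$ with $j\leq k$ vanish, and $I\otimes^{\mathbf L}B$ is exact up to degree $k$. Conversely, if it is exact in degree $j$ then $H_j(B)$ embeds in $H_j((R/I)\otimes^{\mathbf L}B)$, which is annihilated by $I$.\fin

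\subsection{The coset complex and its half-spaces}\label{ultra}

We fix a finite set $\mathcal W\subset A^*$ and we denote by $\EE$ the finite set of subspaces spanned by subsets of $\mathcal W$. In the rest of Section \ref{cos}, $\uu$ is any finite dimensional real nilpotent Lie algebra graded by $A^*$, with weights in $\mathcal W$. Zero is allowed to be a weight of $\uu/[\uu,\uu]$. For $E\in\EE$, let $\jj_E(\uu)$ be the ideal generated by the $\uu_\lambda$ with $\lambda\notin E$.

Let $\omega$ be a non-principal ultrafilter, let $^*\R$ and $^*\!A$ be the ultrapowers, and let $\nu\geq1$ be an element of $^*\R$. With $C$ ranging over the real numbers, we put
$$
\OO=\bigcup_C\{x\in{}^*\R\mid |x|\leq C\},\qquad
\KK=\bigcup_C\{x\in{}^*\R\mid |x|\leq e^{C\nu}\},
$$
$$
\AAA=\bigcup_C\{a\in{}^*\!A\mid |a|\leq C\nu\}.
$$
Both $\OO$ and $\KK$ are $\R$-algebras. We use boldface for groups of $\KK$-points, as in $\mathbf U=\exp(\uu\otimes\KK)$ and $\mathbf J_E=\exp(\jj_E\otimes\KK)$. They are rational groups. For $a\in\AAA$,
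$$
\mathbf U(a)=\exp\Big(\bigoplus_\lambda\uu_\lambda\otimes e^{\lambda(a)}\OO\Big)=\{u\mid |u|_a\in\OO\}
$$
is a rational subgroup of $\mathbf U$. We write $\mathbf U(a_0,\dots,a_j)=\bigcap_i\mathbf U(a_i)$. The {\it coset complex} is
$$
\YY_j(\uu)=\bigoplus_{(a_0,\dots,a_j)\in\AAA^{j+1}}\Lambda\big[\mathbf U/\mathbf U(a_0,\dots,a_j)\big].
$$
Its $i$-th face map omits $a_i$ and enlarges the coset. The $\OO$-modules $e^{\lambda(a)}\OO$ are totally ordered by inclusion. Consequently, for a graded ideal $\jj$, the group $\mathbf U(a_0,\dots,a_j)$ projects onto the corresponding group of $\uu/\jj$, and $\YY(\uu)/\mathbf J=\YY(\uu/\jj)$.

A {\it half-space of direction} $\alpha\in\mathcal W$ is a set
$$
H(\alpha,x)=\{a\in\AAA\mid x\in e^{\alpha(a)}\OO\},\qquad x\in\KK\setminus\{0\}.
$$
Half-spaces of the same direction are nested. If $\alpha=0$ they are empty or equal to $\AAA$. For a finite family $S$ of half-spaces, each given with its direction, $\YY(\uu,S)$ is the quotient of $\YY(\uu)$ by the summands for which $a_0,\dots,a_j$ all lie in one member of $S$. It is an admissible complex.

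\begin{lemma}[contraction]\label{contr}
Let $v\in A$ be such that $\lambda(v)\geq0$ whenever $\lambda$ is a weight of $\uu$ or a direction of $S$. Let $\mathfrak p$ be the ideal $\bigoplus_{\lambda(v)>0}\uu_\lambda$. Then $\mathbf P$ acts trivially on $H_*(\YY(\uu,S))$, and $\YY(\uu,S)\to\YY(\uu/\mathfrak p,S)$ is a quasi-isomorphism.
\end{lemma}

\pf Let $t=C\nu$ with $C>0$. We have $\mathbf U(a)\subset\mathbf U(a+tv)$, and $H+tv\subset H$ for $H\in S$. So adding $tv$ to all the heights and enlarging the cosets defines a chain map $\tau$, and the usual prism operator is a homotopy from the identity to $\tau$.

Let $g\in\mathbf P$ and let $z$ be a cycle. If $C$ is large then $u^{-1}gu\in\mathbf U(a+tv)$ for the finitely many heights $a$ and coset representatives $u$ appearing in $z$. Then $\tau(gz)=\tau(z)$, so $gz$ and $z$ are homologous. The second statement follows from Lemma \ref{ideals}, (c), with $r=1$.\fin

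\subsection{The vanishing theorem}

Let $\EE(S,k)$ be the set of those $E\in\EE$ which have dimension at most $k$ and contain all the directions of $S$. An empty product of ideals is the whole ring.

\begin{theorem}\label{van}
The ideal $\prod_{E\in\EE(S,k)}I(\mathbf J_E(\uu))$ annihilates $H_j(\YY(\uu,S))$ for all $j\leq k$.
\end{theorem}

\pf We use induction on $\dim\uu$, for all $S$ simultaneously. Let $\uu=0$. If $\EE(S,k)\neq\emptyset$ the ideal is zero. Otherwise the directions of $S$ span a space of dimension greater than $k$, and the homology vanishes up to degree $k$ by Lemma \ref{nerve} in the Appendix.

If $\uu\neq0$ we write $\uu=\uu'\oplus\R X$, where $\uu'$ is a graded ideal and $X\in\uu_\alpha$. We split $\EE(S,k)$ into the set $\EE_1$ of subspaces containing $\alpha$ and its complement $\EE_2$. In $\Lambda[\mathbf U']$ we consider the ideals
$$
\mathfrak a=\prod_{E\in\EE_1}I(\mathbf J_E(\uu')),\qquad
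\mathfrak b=\prod_{E\in\EE_2}I(\mathbf J_E(\uu')).
$$
If $E\in\EE_1$ then $\bigoplus_{\lambda\notin E}\uu_\lambda$ is contained in $\uu'$ and is stable under $\ad X$. Hence $\jj_E(\uu')=\jj_E(\uu)$, and $\mathfrak a$ is invariant under conjugation by $\mathbf U$. Let $M=H_j(\YY(\uu,S))$, with $j\leq k$.

\medskip

{\sc Step 1.}\quad We show that $\mathfrak a\mathfrak bM=0$.

For $x\in\KK$, let $\YY^x$ be the subcomplex of $\YY(\uu)$ spanned by the cosets which meet $e^{xX}\mathbf U'$. These subcomplexes are invariant under $\mathbf U'$ and their sum is $\YY(\uu)$. We have $\YY^0=\YY(\uu')$ and $\YY^x=e^{xX}\YY^0$. The image of $\mathbf U(a_0,\dots,a_j)$ in $\mathbf U/\mathbf U'=\KK$ is $\bigcap_ie^{\alpha(a_i)}\OO$. Therefore a basis element of $\YY^x$ belongs to $\YY^y$, $y\neq x$, if and only if all its heights lie in $H(\alpha,x-y)$.

Let $x_0=0,x_1,\dots,x_N$ be distinct, and let $F_l$ be the image of $\YY^{x_0}+\dots+\YY^{x_l}$ in $\YY(\uu,S)$. Then
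$$
F_0=\YY(\uu',S),\qquad F_l/F_{l-1}\simeq\YY(\uu',S\cup\{H_l\}),
$$
where $H_l$ is the largest of the half-spaces $H(\alpha,x_l-x_i)$, $i<l$. In the second formula the action of $\mathbf U'$ is twisted by a conjugation, which preserves $\mathfrak a$. Since $\EE(S\cup\{H_l\},k)=\EE_1$, the induction hypothesis shows that $\mathfrak a$ annihilates $H_j(F_l/F_{l-1})$ and that $\mathfrak a\mathfrak b$ annihilates $H_j(F_0)$. So $H_j(F_N)$ is annihilated by $\mathfrak a\mathfrak b\mathfrak a^N$, which equals $\mathfrak a\mathfrak b$ by Lemma \ref{ideals}, (a). Every cycle lies in some $F_N$, whence the claim.

\medskip

{\sc Step 2.}\quad For $E\in\EE_2$, let $\jj'_E=\sum_{i\geq0}(\ad X)^i\jj_E(\uu')$ be the ideal of $\uu$ generated by $\jj_E(\uu')$. It is graded and it is contained in $\uu'$. We show that $\mathfrak a\prod_{E\in\EE_2}I(\mathbf J'_E)$ annihilates $M$.

For $x\in\Z$, let $I_E^x$ and $\mathfrak b^x$ be the conjugates of $I(\mathbf J_E(\uu'))$ and of $\mathfrak b$ by $e^{xX}$. Lemma \ref{ideals}, (a), applies to these ideals of $\Lambda[\mathbf U']$. As $M$ is a $\mathbf U$-module, Step 1 gives $\mathfrak a\mathfrak b^xM=0$ for all $x$.

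Choose $p\geq 1$ with $(\ad X)^p=0$. For every set $T$ of $p$ integers we have $\jj'_E=\sum_{x\in T}e^{x\,\ad X}\jj_E(\uu')$, because a Vandermonde matrix is invertible. Hence
$$
I(\mathbf J_E')=\sum_{x\in T}I_E^x .
$$
We multiply these identities over all the $p$-element subsets $T$ of $Z=\{0,1,\dots,p(|\EE_2|+1)\}$. The left side does not change, by idempotence. So $I(\mathbf J'_E)$ is a sum of products $\prod_{x\in B_E}I_E^x$ in which $B_E$ meets every $T$, that is, $B_E$ omits fewer than $p$ elements of $Z$. If one such set $B_E$ is chosen for each $E\in\EE_2$, the chosen sets have a common element. It follows that $\prod_{E\in\EE_2}I(\mathbf J'_E)\subset\sum_{x\in Z}\mathfrak b^x$, which proves the claim.

\medskip

{\sc Step 3.}\quad The subgroups $\mathbf J_E(\uu)$, $E\in\EE_1$, and $\mathbf J'_E$, $E\in\EE_2$, are normal in $\mathbf U$. By Step 2 the product of their ideals in $\Lambda[\mathbf U]$ annihilates $H_j(\YY(\uu,S))$ for $j\leq k$. By Lemma \ref{ideals}, (c), the cube of $\YY(\uu,S)$ with respect to this family is exact up to degree $k$.

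Let $E\in\EE_2$. The weights of $\uu'/\jj'_E$ lie in $E$, and there is $v\in A$ on which $E$ vanishes and such that $\alpha(v)>0$. We apply Lemma \ref{contr} to $\uu/\jj'_E$ and $v$. The ideal $\mathfrak p$ is $\R X$, so $\jj'_E+\R X=\jj_E(\uu)$, and
$$
\YY(\uu,S)/\mathbf J'_E\longrightarrow\YY(\uu,S)/\mathbf J_E(\uu)
$$
is a quasi-isomorphism. We put $\mathbf J'_E$ last in the family. Lemma \ref{ideals}, (b), and the five lemma show that replacing it by $\mathbf J_E(\uu)$ does not change the homology of the cube. We do this for each $E\in\EE_2$ and conclude by Lemma \ref{ideals}, (c).\fin

\section{Filling in solvable groups}\label{main}

Let $G=U\rtimes A$ be a diagonal group and let $\mathcal W$ be the set of weights of $\uu$. We enumerate $\EE$ as $E_1,\dots,E_r$, with nondecreasing dimensions $e_i$, and we put $J_i=\exp\jj_{E_i}(\uu)$. Then $E_1=0$ and $J_1=U$, since no principal weight is zero. The group $J_r$ is trivial. For a complex $B$ as in Section \ref{straight} we write
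$$
Q_i(B)=Q(J_1,\dots,J_i;B),\qquad P_i(B)=Q(J_1,\dots,J_{i-1};B/J_i).
$$
Thus $Q_0(B)=B$, and $Q_i(B)$ is the fiber of $Q_{i-1}(B)\to P_i(B)$. The complex $Q_r(B)$ is the fiber of an identity map, so it is exact, and polynomially exact if $B=\LL(G)$. A descending induction using Remark \ref{fib}, (b), gives the following.

\begin{itemize}
\item[$(*)$] If all the pieces $P_i(B)$ are exact (or polynomially exact) in degree $k$, then so is $B$.
\end{itemize}

\subsection{The pieces in low degrees}

Let $\XX(G)$ be the complex spanned by the tuples of points of $\mathbf U\times\AAA$ whose width belongs to $\OO$, and let $\XX(G)/J=\XX(G/J)$. A tuple $((u_i,a_i))_i$ has this property if and only if all the $u_i$ lie in one left coset of $\mathbf U(a_0,\dots,a_j)$. Sending the tuple to this coset defines a chain map $\XX(G)\to\YY(\uu)$ which commutes with projections.

This map is a quasi-isomorphism. Indeed, consider the bisimplicial set of all $(a_0,\dots,a_p;u_0,\dots,u_q)$ with the $u_i$ in one left coset of $\mathbf U(a_0,\dots,a_p)$. The chain complex of its diagonal is $\XX(G)$. For $p$ fixed it is a disjoint union of full simplices, indexed by the basis of $\YY_p(\uu)$. The Eilenberg--Zilber theorem gives the claim. Hence the cubes of $\XX(G)$ and of $\YY(\uu)$ have the same homology.

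\begin{proposition}\label{low}
For every $\nu$, the complex $P_i(\XX(G))$ is exact in all degrees smaller than $e_i$. If $E_i\neq0$ is not positively spanned by principal weights, then it is exact in all degrees.
\end{proposition}

\pf We work with $\YY(\mathfrak v)$, where $\mathfrak v=\uu/\jj_{E_i}(\uu)$. Every $E\in\EE$ of dimension smaller than $e_i$ is among $E_1,\dots,E_{i-1}$. So the first statement follows from Lemma \ref{ideals}, (c), and from Theorem \ref{van} applied to $\mathfrak v$, $S=\emptyset$ and $k=e_i-1$.

The weights of $\mathfrak v$ are sums of principal weights of $\uu$ lying in $E_i$. In the second case the cone generated by the latter is not all of $E_i$. So there is $v\in A$ on which $E_i$ does not vanish and on which all the weights of $\mathfrak v$ are nonnegative. Let $E$ be spanned by the elements of $\mathcal W\cap E_i$ which vanish on $v$. Then $\dim E<e_i$, and $\jj_E(\mathfrak v)$ is the ideal $\mathfrak p$ of Lemma \ref{contr}. Thus $I(\mathbf J_E(\mathfrak v))$ annihilates all the homology of $\YY(\mathfrak v)$, and Lemma \ref{ideals}, (c), applies again.\fin

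We now come back from the ultrapower to the group.

\begin{lemma}\label{unif}
Suppose that a cube of $\XX(G)$ is exact in degree $j$ for every $\nu$. Then for every $N$ there is $N'$ with the following property. Let $\rho\geq1$ and let $z$ be a $j$-cycle in the corresponding cube of $\TT(G)$, made of at most $N$ tuples, of width at most $N$, with vertices of size at most $\rho$. Then $z$ bounds a chain made of at most $N'$ tuples, of width at most $N'$, with vertices of size at most $N'\rho$. The same holds for the augmented complexes $\XX(G)\to\Lambda$ and $\TT(G)\to\Lambda$.
\end{lemma}

\pf Otherwise, for some $N$ and for every positive integer $l$ there are $z_l$ and $\rho_l$ for which the conclusion fails with $N'=l$. Let $\nu$ be the class of the sequence $(\rho_l)$. As $\Lambda$ is finite, we may suppose that the number of tuples of $z_l$, their coefficients and their positions in the cube do not depend on $l$, $\omega$-almost surely. Then $(z_l)$ defines a cycle in the cube of $\XX(G)$. It bounds a finite chain $y$.

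We represent the vertices of $y$ by sequences and obtain chains $y_l$. The equation giving $\partial y$ follows from finitely many equalities between vertices and projections of vertices, so $\partial y_l=z_l$ $\omega$-almost surely. Moreover, $\omega$-almost surely the number of tuples of $y_l$ and their widths are at most $C$, and the sizes are at most $C\rho_l$, with $C$ independent of $l$. This is a contradiction.\fin

\begin{cor}\label{lowpol}
The piece $P_i(\LL(G))$ is polynomially exact in degree $k$ if $k<e_i$, and also if $E_i\neq 0$ is not positively spanned by principal weights.
\end{cor}

\pf In both cases $P_i(\XX(G))$ is exact in all degrees up to $k$. Tuples of diameter at most $1$ have bounded width, and they span a subcomplex of $P_i(\TT(G))$. For such a tuple $s$, of degree at most $k$ in the cube, we define $h(s)$ by induction on the degree, starting from the lowest one, and we extend $h$ linearly. Namely, $s-h(\partial s)$ is a cycle, and $h(s)$ is a filling of it given by Lemma \ref{unif}.

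There are finitely many degrees. So $h(s)$ has a bounded number of tuples, of bounded width, and its vertices have size at most $Cn$ if those of $s$ have size at most $n$. The cycle $z$ given by Lemma \ref{small} equals $\partial h(z)$, and $\st(h(z))$ has complexity at most $n^C$ by (\ref{lip}).\fin

\subsection{The pieces in high degrees}

\begin{proposition}\label{high}
If the weights of a diagonal group $G$ lie in a subspace $E$ of dimension $e$, then $\LL(G)$ is polynomially exact in every degree $j>e$.
\end{proposition}

\pf By Lemma \ref{small} it is enough to fill $\st(z)$, where $z$ is a cycle made of tuples of diameter at most $1$, having at most $n$ vertices in all, of size at most $n$.

Let $E^\perp\subset A$ be the common kernel of $E$. We cover $A/E^\perp\simeq\R^e$ by sets $W$ of bounded diameter, with multiplicity at most $e+1$, so that every set of diameter at most $1$ is contained in one of them. For each $W$ consider the vertices of $z$ whose heights project into $W$, and join two of them if their distance is at most $1$. We call the components of this graph {\it clusters}.

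The norms $|\cdot|_a$ with $a$ projecting into $W$ are uniformly equivalent. If $(u,a)$ and $(u',a')$ are in one cluster then $u^{-1}u'$ is a product of at most $n$ elements which are bounded for these norms. Since $U$ is nilpotent, every tuple contained in a cluster has width at most $n^C$.

Let $\Sigma$ be the union of the full abstract simplices on the clusters. Every tuple of $z$ lies in a cluster, so $z$ is a cycle in the ordered chain complex of $\Sigma$. A vertex belongs to at most $e+1$ clusters, and nonempty intersections of our simplices are simplices. By the nerve theorem $H_j(\Sigma)=0$. Thus $z=\partial y$, where $y$ is made of tuples contained in clusters. There are at most $n^{j+2}$ such tuples, so $\st(y)$ has complexity at most $n^C$ by (\ref{lip}).\fin

\noindent{\bf Proof of Theorem \ref{T1}, (1).}\quad Let $G$ be diagonal and let $k\geq1$ be noncritical. All the groups which appear in $P_i(\LL(G))$ have their weights in $E_i$. If $k>e_i$, Proposition \ref{high} and Remark \ref{fib}, (a), show that this piece is polynomially exact in degree $k$. If $k\leq e_i$ the same is true by Corollary \ref{lowpol}, because $k$ is not critical. By $(*)$, $\LL(G)$ is polynomially exact in degree $k$.

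Now let $G$ be triangulable and let $z$ be a simplicial $k$-cycle of volume $V\geq2$. The connected components of its support carry cycles, so we may suppose that it is connected. After a left translation it lies within distance $CV$ of the identity. By Lemma \ref{model} it has complexity at most $V^C$ in $G_0$. There it bounds a chain of complexity at most $V^C$, which has mass at most $V^C$ in $G$ by the same lemma. We translate back and apply the deformation theorem.\fin

\subsection{Exponential filling in the critical dimensions}

\begin{proposition}\label{hard}
Let $k$ be critical for the diagonal group $G$. For every large $T$ there is an integral $k$-cycle $z_T$, made of a bounded number of $CT$-Lipschitz simplices with bounded coefficients and with heights of norm at most $CT$, all of whose fillings over $\Z$ or over $\Lambda$ have mass at least $ce^T$.
\end{proposition}

\pf Let $\lambda_1,\dots,\lambda_q$ be distinct principal weights positively spanning a space $E$ of dimension $k$. We choose $X_i\in\uu_{\lambda_i}$ and linear forms $x_i$ on $\uu$ such that $x_i(X_i)=1$ and $x_i$ vanishes on $[\uu,\uu]$ and on the other weight spaces. They define a homomorphism $x:U\to\R^q$. Let $B$ be a complement of $E^\perp$ in $A$ and let $\mathrm{pr}:A\to B$ be the projection along $E^\perp$.

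Let $\Gamma$ be the free nilpotent group on $g_1,\dots,g_q$, of the same class as $U$. By Lemma \ref{ore} there is an element $\eta=\sum c_\gamma\gamma$ of $\bigcap_i\Z[\Gamma](g_i-1)$ whose image in $\Z[\Z^q]$ has constant coefficient $\pm1$.

\medskip

{\sc Step 1.}\quad We construct the cycle. Let $D\subset B$ be a convex polytope with $0$ in its interior. At each nonzero point of $B$ some $\lambda_i$ is positive. We triangulate $\partial D$ so finely that for each closed simplex $\tau$ the set $L(\tau)=\{i\mid\lambda_i>0\mbox{ on }\tau\}$ is nonempty. Let $\Gamma_\tau$ be generated by the $g_i$, $i\in L(\tau)$. This group increases when $\tau$ is replaced by a face.

Consider the double complex over $\Z$ generated by the products $\tau\times(\gamma_0,\dots,\gamma_l)$ in which all the $\gamma_i$ lie in one left coset of $\Gamma_\tau$. For $\tau$ fixed these tuples form a resolution of $\Z[\Gamma/\Gamma_\tau]$. So the total complex is quasi-isomorphic to $\bigoplus_\tau\tau\times\Z[\Gamma/\Gamma_\tau]$. The cycle $\partial D\times\eta$ has image zero there, by the choice of $\eta$. Hence it is a boundary $\partial y$, and $z=D\times\eta-y$ is a $k$-cycle, which does not depend on $T$.

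Let $\rho_T:\Gamma\to U$ send $g_i$ to $\exp(e^TX_i)$, and fix $C_0$ such that $C_0\lambda_i\geq1$ on $\tau$ whenever $i\in L(\tau)$. We map each cell of $z$ into $G$ by
$$
(b,t)\longmapsto\big(\mathrm{bar}(t;\rho_T\gamma_0,\dots,\rho_T\gamma_l),\ C_0Tb\big),
$$
and we triangulate the products in the standard way. This gives $z_T$. Over $\tau$, each $\gamma_0^{-1}\gamma_i$ is a fixed word in the generators of $\Gamma_\tau$, whose images have bounded norm at all the heights in $C_0T\tau$. So these maps are $CT$-Lipschitz.

\medskip

{\sc Step 2.}\quad We estimate the fillings. Let
$$
\Phi:G\to B\times\R,\quad \Phi(u,a)=(\mathrm{pr}(a),|x(u)|),\qquad
\Omega=\{|b|<1\}\times(0,e^T).
$$
The map $\Phi$ is locally Lipschitz. Its differential is bounded where $|\mathrm{pr}(a)|\leq1$, since the $\lambda_i(a)$ are bounded there.

The part of $\Phi(z_T)$ which comes from $y$ lies over $C_0T\partial D$, away from $\{|b|<1\}$. The rest is $\sum c_\gamma\,(C_0TD)\times\{e^T|\bar\gamma|\}$, where $\bar\gamma\in\Z^q$ is the image of $\gamma$. The sheets at level $0$ have total coefficient $\pm1$ and the others are at level at least $e^T$. So $\Phi(z_T)$ has winding number $\pm1$ around every point of $\Omega$. Over either ring, the image of a filling of $z_T$ must therefore cover $\Omega$. By the area formula the filling has mass at least $ce^T$.\fin

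\noindent{\bf Proof of Theorem \ref{T1}, (2).}\quad Let $G$ be triangulable and let $z_T$ be the cycles constructed in $G_0$. By Lemma \ref{model} they have mass at most $T^C$ in $G$. We deform $z_T$ into a simplicial cycle $z_T'$ of volume at most $T^C$. Consider a filling of $z'_T$ of minimal volume $M$. Each component of its support meets $z'_T$, so it lies within distance $CM$ of $z'_T$. Projecting to the nilpotent group $G/U$ we see that $|a|\leq(T+M)^C$ on it. Thus $z_T$ has a filling of mass at most $(T+M)^C$ in $G_0$. Proposition \ref{hard} gives $M\geq e^{cT}$ for large $T$.\fin

\subsection{Sharp filling orders}

\noindent{\bf Proof of Theorem \ref{T2}.}\quad (1) The cycle $z_T$ has mass at most $CT^k$, so Proposition \ref{hard} and the deformation theorem give the lower bound. A tuple of diameter at most $\rho$, $\rho\geq1$, has width at most $e^{C\rho}$, and by (\ref{lip}) its straight simplex has mass at most $e^{C\rho}$. Lemma \ref{scales}, applied to $\Theta=\st$, gives the upper bound $\exp(CV^{1/k})$. This bound holds over both rings and for every $k\geq1$.

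\smallskip

(2) By Proposition \ref{low}, for $i\geq2$ the piece $P_i(\XX(G))$ is exact in all degrees up to $k$. The piece $P_1(\XX(G))$ is the complex of a full simplex. By $(*)$, $\XX(G)$ is exact in degrees $1,\dots,k$. By Theorem \ref{van} with $k=0$, the group $\mathbf U$ acts trivially on $H_0(\YY(\uu))$, so $H_0(\YY(\uu))=H_0(\YY(0))=\Lambda$. Thus the augmented complex is exact in degrees $0,\dots,k$.

We define an equivariant chain map $\Psi:\TT(G)\to\TT(G)$ in degrees up to $k+1$, by induction. Let $\rho_0\geq1$ bound the diameters of the simplices of the triangulation. If $s$ has diameter at most $\rho_0$ we put $\Psi(s)=s$. If $s$ has diameter $\rho>\rho_0$ and first vertex the identity, $\Psi(s)$ is a filling of $\Psi(\partial s)$ given by Lemma \ref{unif}. We extend by left translations, which preserve widths. By induction, for such an $s$ the chain $\Psi(s)$ has a bounded number of tuples, of bounded width, with vertices of size at most $C\rho$.

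By (\ref{lip}), $\Theta=\st\circ\Psi$ sends a tuple of degree $k+1$ and diameter at most $\rho$, $\rho\geq 1$, to a chain of mass at most $C\rho^{k+1}$. Lemma \ref{scales} gives $\FV^{k+1}_\Lambda(V)\leq CV^{(k+1)/k}$. If $k<\dim A$ the lower bound comes from the round $k$-spheres in $A$, because the projection $G\to A$ is a $1$-Lipschitz retraction.\fin

\noindent{\bf Proof of Corollary \ref{C3}.}\quad Let $\uu=\R^3\oplus\bigwedge^2\R^3$ be the free $2$-step nilpotent Lie algebra on $X_1,X_2,X_3$, and let $A=\{a_1+a_2+a_3=0\}$ act on $X_i$ with weight $a_i$. The totally positive units of a totally real cubic field form a lattice in $A$ and preserve a lattice $L\subset\R^3$. They also preserve the lattice $\exp(L\oplus\frac12\bigwedge^2L)$ of $U$. So $G=U\rtimes A$ has a cocompact polycyclic lattice, of Hirsch length $8$. The only critical integer is $2$, and Theorem \ref{T2}, (2), shows that $\FV^2_\Lambda$ is quadratic.

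Over $\Z$ we use the central extension argument of \cite{CT}. The relations
$$
[X_1,[X_2,X_3]]=-[X_2,[X_3,X_1]]=Z,\qquad [X_3,[X_1,X_2]]=[X_i,[X_i,X_j]]=0
$$
define a central extension of $\uu$ in which $Z$ has weight zero, hence a central extension of $G$ by $\R$. The curvature of a left invariant connection on it is a bounded closed $2$-form on $G$. Each $g_i=\exp(e^TX_i)$ has length at most $CT$ in the extension. So $[g_1,[g_2,g_3]]$ gives a loop of length at most $CT$ in $G$, with holonomy $\pm e^{3T}+O(T)$. By Stokes' formula its integral fillings have mass at least $ce^{3T}$. The exponential upper bound was obtained in the proof of Theorem \ref{T2}, (1).\fin

\section{Appendix}

The first lemma starts the induction in Theorem \ref{van}. We keep the notations of Section \ref{ultra}.

\begin{lintro}\label{nerve}
If the directions of $S$ span a space $E$ of dimension $e$, then $H_j(\YY(0,S))=0$ for $j\neq e$.
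\end{lintro}

\pf If a member of $S$ equals $\AAA$ the complex is zero. Empty members have direction zero and may be dropped, and the case $S=\emptyset$ is clear. So we suppose that each $H(\alpha,x)\in S$ is a nonempty proper subset of $\AAA$. Then $\alpha\neq0$ and $\big|\log|x|\big|\leq C\nu$. The complex $\YY(0,S)$ is that of a full simplex relative to a union of full subsimplices. Hence its $j$-th homology is $\widetilde H_{j-1}(N)$, where $N$ is the nerve of $S$.

We choose a point in every nonempty intersection of members of $S$. For a large real $C$, the open half-space $\{a\in{}^*\!A\mid\alpha(a)>\log|x|-C\}$ contains all the chosen points of $H(\alpha,x)$. Conversely, suppose that some of these open half-spaces intersect. A minimal face of the intersection of their closures is defined by linear equations with real coefficients and with constant terms $O(\nu)$. So it contains a point of $\AAA$, which lies in the corresponding members of $S$. Thus the open half-spaces also have nerve $N$.

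By \L o\'s's theorem, $N$ is the nerve of a family of open half-spaces of $A$ with the same directions. Their union is $(\R^e\setminus P)\times E^\perp$, where $P$ is a closed convex polyhedron containing no line. It is contractible if $P$ is empty or unbounded, and otherwise it has the homotopy type of the sphere of dimension $e-1$.\fin

\begin{lintro}\label{ore}
Let $\Gamma$ be a nilpotent group generated by $g_1,\dots,g_q$. There is $\eta\in\bigcap_i\Z[\Gamma](g_i-1)$ whose image in the group ring of $\Gamma/[\Gamma,\Gamma]$ is $\prod_i(g_i-1)^{b_i}$, for some integers $b_i\geq1$.
\end{lintro}

\pf We use induction on the class, the abelian case being clear. We construct $\eta=f_q\cdots f_1$ from right to left. Suppose that $\eta'=f_{i-1}\cdots f_1$ is defined, and let $F$ be its support together with the identity. The elements $\gamma g_i\gamma^{-1}$, $\gamma\in F$, generate a subgroup of $\langle g_i\rangle[\Gamma,\Gamma]$, which has smaller class than $\Gamma$. By induction there is
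$$
f_i\in\bigcap_{\gamma\in F}\Z[\Gamma](\gamma g_i\gamma^{-1}-1)
$$
whose image modulo $[\Gamma,\Gamma]$ is a positive power of $g_i-1$. Then $f_i\gamma\in\Z[\Gamma](g_i-1)$ for all $\gamma\in F$, so $f_i\eta'$ belongs to this left ideal. The later factors multiply on the left and do not affect this.\fin

The last lemma is the approximation method of R. Young \cite{Y1}, \cite{Y2}, in a form valid for both rings of coefficients. Let $G$ be a diagonal group and let $\rho_0$ bound the diameters of the simplices of its triangulation.

\begin{lintro}\label{scales}
Let the coefficients be $\Z$ or $\Lambda$. Let $\Theta:\TT(G)\to\LL(G)$ be a chain map defined in degrees up to $k+1$ and equal to $\st$ on the tuples of diameter at most $\rho_0$. Suppose that it sends each tuple of degree $k+1$ and diameter at most $\rho$ to a chain of mass at most $\varphi(\rho)$. Then
$$
\FV^{k+1}(V)\leq CV+CV\sum_{1\leq2^i\leq CV^{1/k}}2^{-ik}\varphi(C2^i).
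$$
\end{lintro}

\pf The group $G$ has finite Assouad--Nagata dimension \cite{HP}. So for each $i\geq1$ it has a countable cover by sets $W$ of diameter at most $C2^i$, of multiplicity at most $C$, such that each ball of radius $2^i$ lies in one of them. Let $\phi_W=\min(1,2^{-i}d(\cdot,G\setminus W))$, and let $\xi_W$ be independent random variables, uniform on $[0,\frac12]$. For a vertex $x$ of the triangulation, let $f_i(x)$ be the set $W$ of the $i$-th cover which maximizes $\phi_W(x)+\xi_W$. It is almost surely unique, and it contains $x$. We put $f_0(x)=\{x\}$.

Suppose that $l+1$ vertices $x_0,\dots,x_l$ of a simplex have distinct images $W_0,\dots,W_l$ under $f_i$. Then for $p=1,\dots,l$,
$$
|\phi_{W_p}(x_0)+\xi_{W_p}-\phi_{W_0}(x_0)-\xi_{W_0}|\leq C2^{-i}.
$$
There are boundedly many choices for the $W_p$. Conditioning on $\xi_{W_0}$, we see that the images are distinct with probability at most $C2^{-il}$.

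We regard the $f_i$ as simplicial maps to the full simplex on the disjoint union of all the covers, with its complex of oriented chains. We order the sets $W$ and choose a point in each of them. Then $\Theta$ gives a chain map from this complex to $\LL(G)$.

Let $z$ be a simplicial $k$-cycle of volume $V$. As in Lemma \ref{small}, it is homologous to $\Theta(f_0z)$ through a chain of mass at most $CV$. The cycles $f_iz$ and $f_{i+1}z$ are homologous through a prism made of the simplices
$$
[f_ix_0,\dots,f_ix_l,f_{i+1}x_l,\dots,f_{i+1}x_k],
$$
where $[x_0,\dots,x_k]$ is a simplex of $z$. By independence each of them is nonzero with probability at most $C2^{-ik}$, and its image under $\Theta$ has mass at most $\varphi(C2^i)$. Finally, for some $i_0\geq 1$ with $2^{i_0}\leq CV^{1/k}$ we have $f_{i_0}z=0$ with probability at least $\frac12$. By Markov's inequality there is an outcome for which this happens and for which the total mass of the prisms is at most three times its expectation. The deformation theorem ends the proof.\fin

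\end{document}
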